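\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{ntt}[lem]{Notation}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\Ns}{\mathcal{N}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\emb}{\operatorname{emb}}

\begin{document}
\begin{abstract}
Let $X$ be a smooth affine variety of dimension $d$ over an algebraically closed field of characteristic zero. We prove that $X$ has a closed embedding into $\A^N$ whenever $2N\geqslant 3d+4$ and the ideal of the diagonal of $X\times X$ is generated by $N-1$ antisymmetric functions. Since $N$ such generators are necessary, this determines the embedding dimension up to one in this range. The result is an algebraic counterpart of Haefliger's embedding theorem.
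\end{abstract}

\title{Equations of the diagonal and embeddings of smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic zero and $X$ a smooth affine $k$-variety of pure dimension $d$. Denote by $\emb(X)$ the least $N$ such that $X$ has a closed embedding into $\A^N$. General projection gives $\emb(X)\leqslant 2d+1$ (see~\cite{Kaliman},~\cite{Srinivas}). Bloch, Murthy and Szpiro~\cite{BMS} used an obstruction in the Chow group of zero-cycles to show that this bound cannot be lowered for all $X$. There remains the problem of deciding when a given $X$ embeds into a smaller affine space. We know of no general existence theorem for $N<2d$.

In topology the problem was solved by Haefliger~\cite{Haefliger} in the metastable range $2N\geqslant 3d+3$: a closed $d$-manifold embeds into $\mathbb{R}^N$ if and only if the complement of the diagonal in its square has an odd map to $S^{N-1}$. For Stein manifolds of dimension $d\geqslant 2$, Eliashberg--Gromov~\cite{EG} and Sch\"urmann~\cite{Schuermann} obtained proper embeddings into $\mathbb{C}^{[3d/2]+1}$. In this paper we prove a theorem of Haefliger's type for affine varieties.

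\subsection*{Odd equations of the diagonal}
Put $A=k[X]$. Let $\sigma(x,y)=(y,x)$ be the involution of $X\times X$ and $I\subset A\otimes A$ the ideal of the diagonal $\Delta$. Write $A\otimes A=S\oplus L$, where $S$ consists of the even (symmetric) and $L$ of the odd (antisymmetric) functions. For $f\in A$ put $\partial f=f(y)-f(x)\in L$.

\begin{dfn}
$\gamma(X)$ is the least number of odd functions that generate $I$.
\end{dfn}

A morphism $F=(f_1,\ldots,f_N)\colon X\to\A^N$ is a monomorphism if and only if $\partial F=(\partial f_1,\ldots,\partial f_N)$ generates $I$. It is a closed embedding if and only if it is moreover finite. Our main result (Theorem~\ref{main}) is the second of the inequalities
\[\gamma(X)\leqslant\emb(X)\leqslant\max\bigl(\gamma(X)+1,\ \lceil 3d/2\rceil+2\bigr).\]
So in this range the embedding problem is reduced, up to one dimension, to counting generators of a module. We do not decide between the values $\gamma(X)$ and $\gamma(X)+1$.

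The number $\gamma(X)$ is often easy to estimate. For instance, a product of smooth affine curves with trivial canonical bundles embeds into $\A^{\lceil 3d/2\rceil+2}$. So does every \'etale Galois cover of odd degree of a hypersurface complement in $\A^d$. If $2n\geqslant 3d+2$, every smooth affine locally closed $d$-dimensional subvariety of $\A^n$ has a closed embedding into $\A^{n+1}$.

\subsection*{The Hilbert square}
Let $\wt H$ be the blow-up of $X\times X$ along $\Delta$, with exceptional divisor $E$ and first projection $p\colon\wt H\to X$. The fiber $p^{-1}(x)$ is $\Bl_xX$, and it meets $E$ in $E_x=\PP(T_xX)$. The quotient $H=\wt H/\sigma$ is the Hilbert scheme of two points on $X$. It is smooth of dimension $2d$ and proper over $\Spec S$. The letter $E$ will also denote the image of $E$ in $H$.

The double cover $q\colon\wt H\to H$ is flat, and $q_*\Os=\Os\oplus\Ls$ for a line bundle $\Ls$ with $q^*\Ls=\Os(-E)$. We regard elements of $L$ as sections of $\Ls$ and of $\Os(-E)$. Their zeros on $H$ and $\wt H$ are always understood in this sense. For a subscheme $Z$ of $H$ or of $H\times\A^1$ we write $\wt Z$ for its preimage under $q$.

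\medskip
Section~\ref{Prelim} collects auxiliary statements. In Section~\ref{Cobordism} we construct a finite map $X\to\A^N$ whose double locus is null-cobordant by a cobordism that is finite over $X$. This is where the additional dimension is spent. In Section~\ref{Moving} we move the map so that the cobordism lies in the fibers of a Noether normalization. Section~\ref{Patching} cancels the double locus by odd functions, and Section~\ref{Removal} replaces these functions by differences $\partial f$. The theorem and its corollaries are proved in Section~\ref{Embedding}.

The method of Section~\ref{Removal} is the removal of singularities of Gromov and Eliashberg~\cite{GE}, which also gives a proof of Haefliger's theorem~\cite{Szucs}. In algebra it works only for double loci that are closed in $X$, and Sections~\ref{Cobordism}--\ref{Patching} serve to arrange this. The patching argument is of the kind used by Quillen~\cite{Quillen} and Mandal~\cite{Mandal}. The finiteness condition on cobordisms is modeled on Voevodsky's framed correspondences~\cite{Voevodsky}.

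\section{Preliminary lemmas}\label{Prelim}

\begin{ntt}\label{numbers}
Until Section~\ref{Embedding} we fix $N$ with $3d+4\leqslant 2N\leqslant 4d$ and put $m=2d+1-N$, $r=N-d$. Then
\[m\geqslant 1,\qquad m+r=d+1,\qquad r\geqslant m+3,\qquad d\geqslant 2m+2.\]
A set of negative dimension is empty. For a morphism $f$ from $X$ to an affine space, $X_c(f)$ is the set of points where $\ker df$ has dimension $c$. We call $c$ the corank.
\end{ntt}

We often use the following dimension count. Suppose a finite-dimensional space of sections generates a vector bundle of rank $n$ on a variety $Z$. Then a general member of any translate of this space vanishes in dimension at most $\dim Z-n$. Its zero scheme is smooth if $Z$ is smooth.

\begin{lem}\label{dictionary}
For a family of elements of $L$ the following are equivalent: it generates the $S$-module $L$; it generates the ideal $I$; it has no common zero on $H$. The same holds over any principal open subset of $\Spec S$.
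\end{lem}
\begin{proof}
The ideal $I$ contains $L$ and is generated by the elements $\partial f$. Taking odd parts gives the first equivalence. The second is clear away from $\Delta$. At $(x,x)$ the family generates $I$ if and only if it spans $T_x^*X$, that is, has no zero on $E_x$.
\end{proof}

\begin{lem}\label{interpolation}
Let $\Sigma\subset H$ be a closed subscheme such that $p\colon\wt\Sigma\to X$ is a closed embedding. Then the maps $S\to k[\Sigma]$ and $\partial\colon A\to\Gamma(\Sigma,\Ls)$ are surjective.
\end{lem}
\begin{proof}
The ring $A$ maps onto $k[\wt\Sigma]=k[\Sigma]\oplus\Gamma(\Sigma,\Ls)$. The two components of $f(x)$ are $(f(x)+f(y))/2$ and $-\partial f/2$.
\end{proof}

Fix a finite-dimensional subspace $V\subset A$ that maps onto every quotient ring of $A$ of length at most $3$. The polynomials of degree at most $2$ in a set of generators of $A$ will do.

\begin{lem}\label{ample}
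Let $x\in X$ and let $\eta\subset\Bl_xX$ be a subscheme of length at most $2$. Then $\partial\colon V\to\Gamma(\eta,\Os(-E))$ is surjective. For a closed subscheme $P\subset X$ there is a finite-dimensional subspace $V_P$ of its ideal with the same property for all $(x,\eta)$ such that $x$ and the image of $\eta$ in $X$ lie outside $P$.
\end{lem}
\begin{proof}
Generators of $\mathfrak m_x$ embed $\Bl_xX$ into some $X\times\PP^n$, so $\mathfrak m_x\to\Gamma(\eta,\Os(-E))$ is onto. Its kernel is an ideal of colength at most $3$, supported at $x$ and at the image of $\eta$. This gives the first claim. For the second, let $V_P$ be spanned by the products of $V$ with a finite set of generators of the ideal of $P$.
\end{proof}

\begin{lem}\label{growth}
Let $\rho\colon X\to\A^n$ be finite and $f\in A$. There is a constant $C$ such that $|f(y)|\leqslant\max(1,|\rho_1(y)|,\ldots,|\rho_n(y)|)^C$ for every point $y$ of $X$ over a non-archimedean valued field in which $k$ is trivially valued.
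\end{lem}
\begin{proof}
Use an equation of integral dependence of $f$ over $k[\rho]$.
\end{proof}

\begin{lem}\label{completion}
Let $R$ be a noetherian ring of dimension at most $m$ and $\tau_0\in R$. Consider a right invertible $d\times N$ matrix over $R$ congruent to $(1_d\ 0)$ modulo $\tau_0$. It forms the first $d$ rows of an invertible matrix congruent to $1_N$ modulo $\tau_0$.
\end{lem}
\begin{proof}
By Bass' theorem~\cite[Ch.~V, \S3]{Bass}, a unimodular row of length at least $m+2$ congruent to $(1,0,\ldots,0)$ modulo $\tau_0$ is carried to $(1,0,\ldots,0)$ by an invertible matrix congruent to $1$ modulo $\tau_0$. Apply this to the first row, clear the rest of the first column by row operations, and continue. All rows that occur have length at least $r+1\geqslant m+2$.
\end{proof}

\begin{lem}\label{patch}
Let $R$ be a noetherian ring, $Q$ a finitely generated $R$-module and $s\in R$. Let $\Phi=\phi+\ldots+\psi\tau^e$ be a row of $r$ elements of $Q[\tau]$. Suppose that $\phi$ generates $Q_{1-s}$, that $\psi$ generates $Q_s$, and that $\Phi$ generates $Q_{s(1-s)}[\tau]$. Then $Q$ is generated by $r$ elements.
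\end{lem}
\begin{proof}
Put $R'=R_{s(1-s)}$. We claim that over $R'$ we have $\Phi(\tau)=\phi\,\alpha(\tau)$ with $\alpha\in\GL_r(R'[\tau])$ and $\alpha(0)=1$.

First localize $R'$ at a maximal ideal $\mathfrak m$. Express $\Phi$ through a minimal set of $n$ generators of $Q_{\mathfrak m}$ by an $n\times r$ matrix of degree $e$. Modulo $\mathfrak m$, this matrix and its leading coefficient are surjective. So one of its maximal minors is monic up to a unit. The cokernel is therefore finite over $R'_{\mathfrak m}$, and it vanishes by Nakayama's lemma. The kernel is projective and becomes free when the monic minor is inverted. Hence it is free by Horrocks' theorem~\cite[Ch.~IV]{Lam}. Thus the matrix consists of the first $n$ rows of an invertible matrix, and the claim holds over $R'_{\mathfrak m}$.

Now consider the elements $a\in R'$ such that $\Phi(\tau+a\tau')=\Phi(\tau)\beta(\tau,\tau')$ for some $\beta\in\GL_r(R'[\tau,\tau'])$ with $\beta(\tau,0)=1$. They form an ideal. Over $R'_{\mathfrak m}$ we can take $a=1$ and $\beta=\alpha(\tau)^{-1}\alpha(\tau+\tau')$. After a substitution $\tau'\mapsto a\tau'$ with a suitable $a\notin\mathfrak m$, this matrix, its inverse and the required identities are defined over $R'$. So the ideal contains $1$, and setting $\tau=0$ proves the claim.

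The claim applies also to $\tau^e\Phi(1/\tau)$. Comparing the two expressions for $\Phi(1)$ we get $\psi=\phi\,\delta(1)$ with $\delta\in\GL_r(R'[\tau])$ and $\delta(0)=1$. By Quillen's splitting lemma (\cite{Quillen}, \cite[Ch.~V, \S1]{Lam}) such a matrix $\delta(1)$ equals $\delta_1\delta_2^{-1}$ with $\delta_1\in\GL_r(R_{1-s})$ and $\delta_2\in\GL_r(R_s)$. The rows $\phi\delta_1$ and $\psi\delta_2$ glue to a set of generators of $Q$.
\end{proof}

\section{A finite null-cobordism}\label{Cobordism}
In this section we turn $N-1$ odd generators of $I$ into a null-cobordism of the double locus of a finite map.

\begin{dfn}\label{defcob}
Let $F\colon X\to\A^N$ be finite. A \emph{null-cobordism} of $F$ is a column $G\in L[\tau]^N$ with $G(0)=\partial F$ whose zero scheme $\Sigma\subset H\times\A^1$ has the following properties. Here $W=\Sigma\cap\{\tau=0\}$.
\begin{itemize}
\item[(1)] $\Sigma$ and $\wt\Sigma$ are smooth of pure dimension $m$, and $W$ is smooth of pure dimension $m-1$. They may be empty.
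\item[(2)] The part of $\Sigma$ over $E$ has dimension at most $m-1$, and $\dim(W\cap E)\leqslant m-2$.
\item[(3)] The projection $\wt\Sigma\to X$ is a closed embedding.
\end{itemize}
\end{dfn}

By (3) we may regard $\Sigma$ as a closed subscheme of $H$ endowed with the function $\tau_0=\tau|_\Sigma$. We denote by $P\cong\wt\Sigma$ the image of $\wt\Sigma$ in $X$. The scheme $W$ is the double locus of $F$. It is cut out on $\Sigma$ by the non-zero-divisor $\tau_0$.

\begin{prop}\label{exists}
If $\gamma(X)\leqslant N-1$, then some finite map $F\colon X\to\A^N$ has a null-cobordism.
\end{prop}
\begin{proof}
Let $g_1,\ldots,g_{N-1}$ generate $L$ and let $\rho\colon X\to\A^d$ be finite. Write $\partial\rho_i=\sum_l a_{il}g_l$ with $a_{il}\in S$, and let $a$ be the square matrix $(a_{il})_{i,l\leqslant d}$. For a large even number $M$ put
\[t_i^-=\sum_{0\leqslant n<M/2}\rho_i(y)^n\rho_i(x)^{M-1-n},\qquad t_i^+=\sigma(t_i^-).\]
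Then $\partial(\rho_i^M)=(t_i^++t_i^-)\partial\rho_i$. Let $t^{\pm}$ be the diagonal matrices with entries $t_i^{\pm}$. Set
\[h=\det(\tau+at^-)-\det(\tau+at^+).\]
Since $\sigma$ interchanges the two determinants, $h\in L[\tau]$.

Take $v_1,\ldots,v_N\in V$. Put $f_i=\rho_i^M+v_i$ for $i\leqslant d$ and $f_i=v_i$ for $i>d$. For large $M$ the map $F=(f_1,\ldots,f_N)$ is finite, by Lemma~\ref{growth} and the valuative criterion. Define
\[G_i=\partial f_i+\tau g_i\quad(i<N),\qquad G_N=\partial f_N+\tau h.\]

Let us check that $\wt\Sigma\to X$ is proper. Consider a point of $\wt\Sigma$ over a discretely valued field, with coordinates $x,y,\tau$, such that $x$ is integral. If $y$ is integral, the point of $\wt H$ is integral. Some $g_i$ generates $\Os(-E)$ there, so $\tau$ is integral as well. It remains to exclude the case $R=\max_i|\rho_i(y)|>1$.

By Lemma~\ref{growth} the values $|g_l|$, $|a_{il}|$, $|\partial v_l|$ are at most $R^C$, where $C$ does not depend on $M$ or on the $v_l$. We take $M>(4d+2)C$. For some $i\leqslant d$ we have $|\tau g_i|=|\partial f_i|=R^M$. Moreover
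\[\tau\,\partial\rho_i=-\sum_{l<N}a_{il}\,\partial f_l,\qquad \max_i|\partial\rho_i|=R.\eqno{(*)}\]
Hence $R^{M-C}\leqslant|\tau|\leqslant R^{M+C}$. By $(*)$ the matrix $\tau+a(t^++t^-)$ sends $\partial\rho$ to a vector with entries of absolute value at most $R^{2C}$. Its own entries are at most $R^{M+C}$. By Cramer's rule its determinant is at most $R^{(d-1)(M+C)+2C}$.

The entries of $at^-$ are at most $R^{M/2+C}$. Compare $\det(\tau+at^+)$ with the determinant just estimated, and $\det(\tau+at^-)$ with $\tau^d$. We get
\[|h-\tau^d|\leqslant R^{(d-1)(M+C)+2C+M/2}<R^{d(M-C)}\leqslant|\tau|^d.\]
So $|\tau h|=|\tau|^{d+1}>R^C\geqslant|\partial f_N|$. This contradicts $G_N=0$, and properness follows.

Now let the $v_i$ be general. Properties (1) and (2) follow from Lemma~\ref{ample}. For (3) we must show that $\wt\Sigma$ contains no subscheme $\eta\subset\Bl_xX\times\A^1$ of length $2$. The pairs $(x,\eta)$ for which $\eta$ embeds into $\Bl_xX$ form a family of dimension $3d+2$. By Lemma~\ref{ample} each of them imposes $2N>3d+2$ conditions, so none occurs. Any other $\eta$ lies on a line $\{\xi\}\times\A^1$. If the linear polynomials $G_1,\ldots,G_{N-1}$ vanished on it, all $g_i$ would vanish at $\xi$, which is impossible.
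\end{proof}

A \emph{shear} of $\A^N$ is an automorphism $u\mapsto u+\varphi(u)v$, where $v\in k^N$ and the polynomial $\varphi$ is invariant under translations along $v$. An automorphism is \emph{tame} if it is a composite of shears and linear maps.

\begin{lem}\label{tame}
If $F$ has a null-cobordism and $\alpha$ is tame, then $\alpha\circ F$ has a null-cobordism with the same $\Sigma$.
\end{lem}
\begin{proof}
For a polynomial $\varphi$, the function $\partial(\varphi(f_1,\ldots,f_{N-1}))$ is an $S$-linear combination of $\partial f_1,\ldots,\partial f_{N-1}$. Hence $\partial(\alpha\circ F)=U\,\partial F$ with $U\in\GL_N(S)$. Take $UG$.
\end{proof}

\begin{lem}\label{image}
Let $F$ have a null-cobordism. The image of $k[F]$ in $k[P]$ is the ring $k[\Sigma]\oplus\tau_0\Gamma(\Sigma,\Ls)$.
\end{lem}
\begin{proof}
It suffices to show that $f\in A$ lies in $B=k[F]$ if and only if $\partial f$ vanishes on $W$. One implication is clear.

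Let $J\subset I$ be the ideal generated by $\partial F$. Then $\wt W=\Proj\Sym(I/J)$, and the fibers of $\wt W\to X$ have length at most $1$. So $I/J$ is locally cyclic, and the fibers of $F$ have length at most $2$. By the first fact, if $\partial f$ vanishes on $W$, then $\partial f\in J$. This means that $1\wedge f=0$ in $\bigwedge^2_BA$, which is the odd part of $A\otimes_BA$.

By the second fact, $A$ is locally generated over $B$ by $1$ and some $u$. Then $A/B\cong B/\mathfrak c$, where $\mathfrak c$ is the conductor. The module $\bigwedge^2_BA$ is the quotient of $B$ by the coefficients of all relations $b_1+b_2u=0$. Here $b_2$ runs through $\mathfrak c$, and $b_1=-b_2u\in\mathfrak c$. So the map $A/B\to\bigwedge_B^2A$, $f\mapsto1\wedge f$, is an isomorphism, and $f\in B$.
\end{proof}

\section{Moving lemma}\label{Moving}
The goal of this section is Lemma~\ref{moving}. We begin with a transversality statement in the spirit of~\cite[Theorem~1.15]{AFKKZ}. Shears that fix a subvariety were used in a similar way in~\cite{Winkelmann}.

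Let $T\subset\A^N$ be a reduced closed subscheme of dimension at most $m$ whose tangent spaces have dimension at most $m+1$. Let $\Gamma$ be the group generated by the shears with $\varphi|_T=0$.

\begin{dfn}
Let $D$ be one of the rings $k$, $k\times k$, $k[\epsilon]/(\epsilon^2)$, and let $\iota\colon\Spec D\to\A^N$ be a closed embedding. If $D\neq k$, we require that $\iota$ factors through the smooth locus of $T$. Let $\Theta\subset D^N$ be the tangent space of $T$ along $\iota$, with $\Theta=0$ for a point outside $T$. A \emph{frame} is a pair $(\iota,u)$, where $u\in(D^N)^s$ consists of $s\leqslant d$ vectors that are independent modulo $\Theta$ at each point of $\Spec D$.
\end{dfn}

The group $\Gamma$ acts by differentials on the affine space of all pairs $(\iota,u)$, and it preserves the set of frames.

\begin{lem}\label{kleiman}
There is an algebraic family $\alpha_t\in\Gamma$, parametrized by an irreducible variety $\Ps$, with the following property. Let $o_z$ be an algebraic family of frames over a variety $Z$ with $\dim Z\leqslant d$. Let $\Omega_z$ be a constructible family of sets of pairs $(\iota,u)$ such that the fiber of $\Omega_z$ over each $\iota$ has codimension at least $c$ in $(D^N)^s$. Then for general $t$
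\[\dim\{z\in Z\mid\alpha_t(o_z)\in\Omega_z\}\leqslant\dim Z-c.\]
\end{lem}
\begin{proof}
The group $\Gamma$ is generated by one-parameter subgroups. By~\cite[Propositions 1.3 and 1.5]{AFKKZ} its orbits are locally closed, and there is a finite product $\Ps_0$ of these subgroups such that $\Ps_0\cdot o=\Gamma o$ for every $o$. Concatenating such products, we get one $\Ps_0$ that works for all $D$ and $s$.

Let $o=(\iota,u)$ be a frame and $v\in k^N$ a general vector. As $2m<N-1$, the projection along $v$ is a closed embedding on $T$. If $\iota$ is a point outside $T$, its image lies outside the image of $T$. So every linear form $\ell\colon D^N\to D$ that kills $\Theta$ and $v$ is the differential along $\iota$ of a $v$-invariant polynomial vanishing on $T$ and on $\iota$. The corresponding shear fixes $\iota$ and sends $u_i$ to $u_i+\ell(u_i)v$. Since $N\geqslant d+m+2$, the values $\ell(u_i)\in D$ can be arbitrary. The general vectors $v$ span $k^N$, so the fiber of $\Gamma o$ over $\iota$ is open in $(D^N)^s$. Therefore $\Omega_z$ meets the orbit of $o_z$ in codimension at least $c$.

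Put $\Ps=\Ps_0^{d+1}$ and $\alpha_t=t_{d+1}\cdots t_1$. Fix $z$. Call $t_i$ good if the orbit map $\Ps_0\to\Gamma o_z$ of the point $t_{i-1}\cdots t_1(o_z)$ has the minimal fiber dimension at $t_i$. The set of $t$ with no good entry has codimension at least $d+1$. On the set where $t_i$ is good, the condition $\alpha_t(o_z)\in\Omega_z$ has codimension at least $c$, as one sees by fixing the other entries. So the incidence set in $\Ps\times Z$ has codimension at least $\min(c,d+1)$. The lemma follows.
\end{proof}

\begin{lem}\label{moving}
Let $F$ have a null-cobordism with $\Sigma\neq\emptyset$. After composing with a tame automorphism we can write $F=(\pi,z)\colon X\to\A^d\times\A^r$ so that:
\begin{itemize}
\item[(1)] $\pi$ is finite;
\item[(2)] $\dim X_c(\pi)\leqslant d-4(c-1)$ for all $c\geqslant2$;
\item[(3)] the set of $(x,[v])\in E$ with $x\in p(\wt\Sigma\cap E)$ and $d\pi(v)=0$ has dimension at most $m$;
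\item[(4)] the sections $\partial\pi_1,\ldots,\partial\pi_d$ of $\Ls$ vanish on $\Sigma$, and their differentials are linearly independent at every point of $\Sigma$.
\end{itemize}
\end{lem}
\begin{proof}
Put $T=F(P)$. By Lemma~\ref{image}, $T$ is a flat double cover of $\Sigma$, and $P\to T$ is an isomorphism over $\Sigma\setminus W$. In particular the tangent spaces of $T$ have dimension at most $m+1$. Since $W\subset\Sigma$, the set $F^{-1}(T)$ equals $P$.

As $d\geqslant 2m+1$, there is a closed embedding $\overline\pi\colon\Sigma\to\A^d$. As $r\geqslant m+1$, the invertible module $\tau_0\Gamma(\Sigma,\Ls)$ has $r$ generators. Together these functions give a second closed embedding of $T$ into $\A^N$. We use the following theorem (\cite{Srinivas}, see also~\cite{Kaliman}): two closed embeddings of an affine scheme $T$ of finite type into $\A^N$ differ by a tame automorphism if $N$ exceeds both $2\dim T+1$ and the dimension of the total tangent space of $T$. By Lemma~\ref{tame} we may thus assume that the first $d$ coordinates restrict on $T$ to the composite of $T\to\Sigma$ and $\overline\pi$.

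Let $\alpha_t$ be the family given by Lemma~\ref{kleiman} for $T$. We will replace $F$ by $\beta\circ\alpha_t\circ F$, where $t$ is general and $\beta$ does not depend on $t$.

\emph{Proof of \textup{(1)}.} Let $X'$ be the image of $\alpha_t\circ F$ for the generic point $t$ of $\Ps$. Choose new linear coordinates defined over $k$. Let $a_1,\ldots,a_m,b_1,\ldots,b_{r-1}$ be a general basis of the span of the first $d$ coordinates, and let $z_1,\ldots,z_r$ be general linear forms. Put
\[z'=(z_1,\ldots,z_{r-1}),\qquad w=(b_1,\ldots,b_{m-1},z_r).\]
Both $a$ and $z'$ are finite on $T$. The forms $z_i$ cut the part of $X'$ at infinity down to dimension $m-2$, and the first $d$ coordinates have no common zero there. Hence $(z',w)$ is finite on $X'$.

Choose monic polynomials $\mu_i\in k[z'][w_i]$ for $i\leqslant m$ and $\nu_i\in k[a][z_i]$ for $i\leqslant r-1$, all vanishing on $T$. Let $\beta$ be the automorphism $a_i\mapsto a_i+\mu_i^{M_1}$ followed by $b_i\mapsto b_i+\nu_i^{M_2}$. It is tame and fixes $T$ pointwise.

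Consider a valued point of $X'$ with $z'$ integral and $R=\max|w_i|>1$. Then $\max|\mu_i|\geqslant R$, while $|a_i|\leqslant R^C$ by Lemma~\ref{growth}. So for $M_1>C$ the map $(a,z')$ is finite after the first step. In the same way, for large $M_2$ the map $(a,b)$ is finite after the second step.

Let $\Pi\colon\A^N\to\A^d$ consist of the components $(a,b)$ of $\beta$. It is a smooth morphism defined over $k$. The map $\pi=\Pi\circ\alpha_t\circ F$ is finite for generic $t$, and hence for all $t$ in a dense open subset of $\Ps$.

\emph{Proof of \textup{(2)} and \textup{(3)}.} For $x\in X$ let $K_x\subset T_xX$ be the preimage under $dF$ of the space $\Theta$ at $F(x)$. The restriction $d\pi|_{K_x}$ does not depend on $t$. Let $\kappa(x)$ be the dimension of its kernel.

The kernel of $dF$ is nonzero only on $p(\wt W\cap E)$, where it is a line. The kernel of the differential of $T\to\Sigma$ is at most a line, and it is nonzero only over $W\cup(\Sigma\cap E)$. So $\kappa\leqslant2$, and the sets $\{\kappa=1\}$ and $\{\kappa=2\}$ have dimensions at most $m-1$ and $m-2$.

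Stratify $X$ so that on each stratum the numbers $\kappa$ and $\dim K_x$ are constant and $T_xX/K_x$ has an algebraically varying basis, lifted to $T_xX$. The image of this basis under $dF$ is a frame, of size $s$ say. The corank of $\pi$ at $x$ is $c$ exactly when the $(s+\kappa)\times s$ matrix of the map $T_xX/K_x\to k^d/d\pi(K_x)$ has a kernel of dimension $c-\kappa$. Since $\Pi$ is smooth, this is a condition of codimension $c(c-\kappa)$ on the frame. Lemma~\ref{kleiman} gives, for $c\geqslant 2$,
\[\dim X_c(\pi)\leqslant\max\bigl(d-c^2,\ m-1-c(c-1),\ m-2-c(c-2)\bigr).\]
As $d-m\geqslant3$, each of the three terms is at most $d-4(c-1)$. This is (2).

Apply the same count to $p(\wt\Sigma\cap E)$, which has dimension at most $m-1$. It shows that the points of corank $c\geqslant1$ in this set form a subset of dimension at most $m-c$. This gives (3).

\emph{Proof of \textup{(4)}.} The functions $\pi_i|_P$ come from $\Sigma$, so the sections $\partial\pi_i$ vanish on $\Sigma$. Along $W$ all $N$ components of $\partial F$ have independent differentials by~\ref{defcob}(1).

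Let $\xi\in\Sigma\setminus W$, viewed as a subscheme of length $2$ in $P$. Suppose that $f=\sum\lambda_i\pi_i$, with $\lambda\in k^d\setminus0$, is such that the differential of $\partial f$ vanishes at $\xi$. Deform the embedding $\xi\to X$ by a vector field $u\in\Gamma(\xi,T_X)$. The derivative of $\partial f$ in this direction is, up to a nonzero constant, the class of $df(u)$ in $\Ls(\xi)=\Os_\xi/k$. So the elements $df(u)$ form an ideal of $\Os_\xi$ contained in $k$. Hence $df|_\xi=0$.

The pullback $\Omega_\Sigma(\xi)\to\Omega_P|_\xi$ is injective. At a ramification point of $P\to\Sigma$ this holds because $d(\epsilon^2)=2\epsilon\,d\epsilon$ is nonzero modulo $\epsilon^2$. So the function on $\Sigma$ induced by $f$ is critical at $\xi$. As $\overline\pi$ is an embedding, the pairs $(\xi,[\lambda])$ with this property form a variety of dimension $d-1$ that does not depend on $t$.

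After stratifying this variety and passing to finite covers, we can choose algebraically an isomorphism $\Spec D\cong\xi$ and $d-m$ vector fields along $\xi$ that form a basis of the normal bundle of $P$. Their images under $dF$ form a frame. The vanishing of $df$ on these vector fields is a condition of codimension $2(d-m)>d-1$. By Lemma~\ref{kleiman} it holds nowhere for general $t$.
\end{proof}

\section{Cancellation of the double locus}\label{Patching}
In this section we remove the zeros of $\partial F$ while keeping its first $d$ components.

\begin{prop}\label{cancel}
Let $F=(\pi,z)$ be as in Lemma~\ref{moving}. Then the $S$-module $Q=L/\sum_iS\,\partial\pi_i$ is generated by $r$ elements.
\end{prop}
\begin{proof}
Let $G$ be the null-cobordism of $F$ and let $Y\subset H$ be the zero scheme of $\partial\pi$. Let $\Ns$ be the conormal bundle of $\Sigma$ in $H\times\A^1$, twisted by $\Ls$. It is free with basis $G$.

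By~\ref{moving}(4) the $\partial\pi_i$ define sections of $\Ns$ that are independent at every point. For $i\leqslant d$ we have $G_i-\partial\pi_i=\tau G_i'$ with $G'_i\in L[\tau]$. Since $\tau_0$ is a non-zero-divisor, $G_i'$ vanishes on $\Sigma$. So $\partial\pi_i\equiv G_i$ modulo $\tau_0\Ns$. By Lemma~\ref{completion} the $\partial\pi_i$ are the first $d$ members of a basis $(1+\tau_0B)G$ of $\Ns$, for some matrix $B$ over $k[\Sigma]$.

Lift $B$ and $\tau_0$ to $S$ by Lemma~\ref{interpolation}. Let $\Phi'$ consist of the last $r$ entries of $(1+\tau B)G$. For $e>\max(2,\deg\Phi')$ put
\[\Phi=\Phi'+\tau^{e-2}(\tau-\tau_0)^2\psi,\]
where $\psi\in(\partial V)^r$ is general. Then $\Phi(0)=\partial z$, and the leading coefficient of $\Phi$ is $\psi$. View $\Phi$ as a section of $(\Ls\boxtimes\Os(e))^r$ over $Y\times\PP^1$. Since $(\partial\pi,\Phi)$ is a basis of $\Ns$, the zero scheme of $\Phi$ is a disjoint union $\Sigma\sqcup\Sigma'$ of closed subschemes.

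We claim that $\Sigma$ and $\Sigma'$ have disjoint images in $\Spec S$. Let $Z\subset Y$ be the preimage of the image of $\Sigma$. By~\ref{moving}(3) we have $\dim Z\leqslant m$. Consider the zeros of $\Phi$ on $Z\times\PP^1$.
\begin{itemize}
\item There are none with $\tau\neq0,\tau_0$, because $\psi$ is general and $r>m+1$.
\item The zeros with $\tau=0$ form $W$, which lies in $\Sigma$.
\item Let $\xi\in\Sigma$ and $\tau=\tau_0(\xi)$. The fiber of $H\to\Spec S$ through $\xi$ is a point or a projective space, and the zeros form a linear subspace of it. The point $\xi$ is isolated in this subspace, so it is the only zero.
\end{itemize}
This proves the claim.

Both images are closed, so there is $s\in S$ equal to $1$ on $\Sigma$ and to $0$ on $\Sigma'$. By Lemma~\ref{dictionary}, $\Phi(0)$ generates $Q_{1-s}$ and $\psi$ generates $Q_s$. The same lemma, applied for each value of $\tau$, shows that $\Phi$ generates $Q_{s(1-s)}[\tau]$. Now apply Lemma~\ref{patch}.
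\end{proof}

\section{From odd functions to differences}\label{Removal}
In this section we replace the remaining $r$ generators, one at a time, by functions of the form $\partial f$.

\begin{prop}\label{removal}
Let $\pi\colon X\to\A^d$ be finite, with $\dim X_c(\pi)\leqslant d-4(c-1)$ for all $c\geqslant2$. Suppose that $L/\sum_iS\,\partial\pi_i$ is generated by $r$ elements. Then $\pi$ extends to a closed embedding $X\to\A^N$.
\end{prop}
\begin{proof}
Let $\Cs$ be the variety of pairs $(x,\eta)$, where $\eta\subset\Bl_xX$ has length $2$ and is not contained in $E_x$. Such an $\eta$ embeds into $X$. The \emph{points} of the pair are $x$ and the points of the image of $\eta$ in $X$.

For a map $f=(f_1,\ldots,f_j)$ beginning with $\pi$, let $\Cs(f)$ be the set of pairs with $\partial f|_\eta=0$. Let $\Cs^0(f)$ be the subset of pairs all of whose points have corank at most $1$ for $f$. For $j=d,\ldots,N$ we construct $f=(f_1,\ldots,f_j)$ and $g_{j+1},\ldots,g_N\in L$ such that $(\partial f,g)$ has no zero on $H$ and, if $j<N$,
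\[\dim\Cs^0(f)\leqslant3d-2j,\qquad\dim X_c(f)\leqslant3d-2j-4(c-1)\quad(c\geqslant2).\eqno{(**)}\]
For $j=N$ the map $f$ is then a finite monomorphism, as required.

The points of a pair in $\Cs(f)$ lie in one fiber of $\pi$, so each of them determines the others up to finitely many choices. Suppose the points are given and their coranks are at most $c$, where $c\geqslant 1$. Then $\eta$ varies in dimension at most $2(c-1)$. The extreme case is a point of $\PP(\ker d_xf)\subset E_x$ with a tangent direction transversal to $E_x$, and each of these two data has at most $c-1$ parameters. Taking $c=1$ we see that $(**)$ holds for $j=d$. For any $j$ we see that $(**)$ implies
\[\dim\bigl(\Cs(f)\setminus\Cs^0(f)\bigr)\leqslant3d-2j-2.\]

Now let $j<N$ and put $n=N-1-j$. For each of the $n$ indices $i>j+1$ replace $g_i$ by $g_i+\lambda_ig_{j+1}$. Here $\lambda_i$ is a general element of the span of $1$ and the functions $v(x)+v(y)$, $v\in V$. Let $\Lambda\subset H$ be the zero scheme of $(\partial f,g_{j+2},\ldots,g_N)$. The section $g_{j+1}$ has no zero on $\Lambda$, and $\wt\Lambda\to X$ is proper because $\pi$ is finite.

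The scheme $\wt\Lambda\cap E_x$ is a linear subspace on which the linear form $g_{j+1}$ has no zero, so it has length at most $1$. A pair in $\Cs(f)$ can lie in $\wt\Lambda$ only if $g_{j+1}$ is invertible on $\eta$. It then imposes $2n$ conditions on the $\lambda_i$, and $2n>3d-2j\geqslant\dim\Cs(f)$. So no such pair occurs. Thus the fibers of $\wt\Lambda\to X$ have length at most $1$, and this map is a closed embedding. Let $P'$ be its image.

By Lemma~\ref{interpolation} there is $f_{j+1}\in A$ with $\partial f_{j+1}=g_{j+1}$ on $\Lambda$. We add to $f_{j+1}$ a general element of $V_{P'}$, which does not affect this equality. Put $f'=(f,f_{j+1})$. Then $(\partial f',g_{j+2},\ldots,g_N)$ has no zero on $H$.

It remains to check $(**)$ for $f'$ when $j+1<N$, that is, when $n\geqslant1$. Over a given $x\in X$ the zero set of $\partial f$ in $\wt H$ has finitely many points outside $E$. It has finitely many points altogether if the corank of $f$ at $x$ is at most $1$. Any such point that can lie in $\wt\Lambda$ imposes $n$ conditions on the $\lambda_i$.

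Hence the pairs in $\Cs^0(f)$ that have a point in $P'$ form a set of dimension at most $\dim\Cs^0(f)-n$. Each of the other pairs in $\Cs^0(f)$ imposes two conditions on $f_{j+1}$, by Lemma~\ref{ample}. Therefore
\[\dim\Cs(f')\leqslant3d-2j-\min(n,2).\]

For $c\geqslant2$ we have $X_c(f')\subset X_{c+1}(f)\cup Z$, where $Z$ is the set of $x\in X_c(f)$ at which $df_{j+1}$ vanishes on $\ker df$. Since $\partial f_{j+1}$ has no zero on $\Lambda$, the set $Z$ does not meet $p(\wt\Lambda\cap E)$. So $\dim(Z\cap P')\leqslant\dim X_c(f)-n$. By Lemma~\ref{ample}, $\dim(Z\setminus P')\leqslant\dim X_c(f)-2$.

If $n\geqslant2$, these estimates give $(**)$ for $f'$. If $n=1$, then $3d-2j=3d-2N+4\leqslant0$. In this case $\Cs(f')$ and all $X_c(f')$ with $c\geqslant 2$ are empty, so $(**)$ holds again.
\end{proof}

\section{The embedding theorem}\label{Embedding}
We can now prove the main result and derive its consequences.

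\begin{thm}\label{main}
Let $X$ be a smooth affine variety of pure dimension $d$ over an algebraically closed field of characteristic zero. If $2N\geqslant3d+4$ and $\gamma(X)\leqslant N-1$, then $X$ has a closed embedding into $\A^N$. Consequently
\[\gamma(X)\leqslant\emb(X)\leqslant\max\bigl(\gamma(X)+1,\ \lceil 3d/2\rceil+2\bigr).\]
\end{thm}
\begin{proof}
Since $\emb(X)\leqslant2d+1$, we may assume that $N$ is as in~\ref{numbers}. By Proposition~\ref{exists} some finite map $F\colon X\to\A^N$ has a null-cobordism. If $\Sigma$ is empty, $F$ is a closed embedding. Otherwise Lemma~\ref{moving} and Proposition~\ref{cancel} provide a map $\pi$ to which Proposition~\ref{removal} applies.
\end{proof}

In the corollaries all varieties are smooth, affine and equidimensional, and $d=\dim X$.

\begin{cor}
If $X$ has an injective unramified morphism to $\A^n$, for example if $X$ is locally closed in $\A^n$, then $\emb(X)\leqslant\max(n+1,\lceil3d/2\rceil+2)$.
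\end{cor}
\begin{proof}
Such a morphism is a monomorphism, so $\gamma(X)\leqslant n$.
\end{proof}

\begin{cor}
If $X\to X_0$ is a finite \'etale Galois cover of odd degree, then $\emb(X)\leqslant\max(\gamma(X_0)+2,\lceil3d/2\rceil+2)$.
\end{cor}
\begin{proof}
The pullbacks of $\gamma(X_0)$ odd generators cut out $X\times_{X_0}X$. This scheme is the disjoint union of the graphs of the elements $g$ of the Galois group. The involution $\sigma$ exchanges the graphs of $g$ and $g^{-1}$, and these are distinct for $g\neq1$. So there is an odd function equal to $\pm1$ on each graph other than $\Delta$. Thus $\gamma(X)\leqslant\gamma(X_0)+1$.
\end{proof}

Let $\mu(X)$ be the least number of generators of the $A$-module $\Omega_X=I/I^2$.

\begin{lem}\label{product}
$\gamma(X_1\times X_2)\leqslant\max\bigl(2\dim X_1+1,\ \mu(X_1)+\gamma(X_2)\bigr)$.
\end{lem}
\begin{proof}
Put $d_1=\dim X_1$ and $\mu=\mu(X_1)$, and let $\Delta_1$ be the diagonal of $X_1$. Lift generators of $\Omega_{X_1}$ to odd functions $u_1,\ldots,u_\mu$ on $X_1\times X_1$. Their zero scheme in $X_1\times X_1$ is a disjoint union $\Delta_1\sqcup Z$. After adding to the $u_i$ general linear combinations of functions $(\partial f)^3$, we have $\dim Z\leqslant2d_1-\mu$.

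Put $n=\max(2d_1+1-\mu,\gamma(X_2))$. Since $n>\dim Z$, there are odd functions $w_1,\ldots,w_n$ on $X_1\times X_1$ with no common zero on $Z$. Let $s$ be an even function equal to $1$ on $\Delta_1$ and to $0$ on $Z$. Let $g_1,\ldots,g_n$ be odd generators of the ideal of the diagonal of $X_2$. Then the $\mu+n$ odd functions $u_i$ and $sg_l+w_l$ generate the ideal of the diagonal of $X_1\times X_2$.
\end{proof}

\begin{cor}
\begin{itemize}
\item[(1)] Let $X=X_1\times X_2$, where both factors have trivial tangent bundle and dimension at least $d/4$. Then $\emb(X)\leqslant\lceil3d/2\rceil+2$. In particular this holds for every product of $d\geqslant2$ curves with trivial canonical bundles.
\item[(2)] For every $X$ and $n\geqslant1$,
\[\emb(X^n)\leqslant\max\bigl((n-1)\mu(X)+2d+2,\ \lceil3nd/2\rceil+2\bigr).\]
\end{itemize}
\end{cor}
\begin{proof}
(1) Let $d_1\geqslant d_2$ be the dimensions of the factors. Since $\gamma(X_2)\leqslant2d_2+1$, Lemma~\ref{product} gives $\gamma(X)\leqslant\max(2d_1+1,d+d_2+1)\leqslant3d/2+1$.

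(2) By Lemma~\ref{product} and induction, $\gamma(X^n)\leqslant(n-1)\mu(X)+2d+1$.

In both cases we conclude by Theorem~\ref{main}.
\end{proof}

\end{document}
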